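\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{adm}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cs}{\mathcal S}
\newcommand{\ca}{\mathcal A}
\newcommand{\cl}{\mathcal L}
\newcommand{\co}{\mathcal O}
\newcommand{\cx}{\mathcal X}
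\newcommand{\sfb}{\mathsf B}
\newcommand{\sfc}{\mathsf C}
\newcommand{\sfe}{\mathsf E}
\newcommand{\sft}{\mathsf T}

\title{Skein Modules at Roots of Unity and Langlands Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study skein modules of $3$-manifolds at roots of unity in every Lie type. A Chebyshev--Frobenius homomorphism is constructed for every almost simple group $G$, every root of unity and every oriented $3$-manifold. For the orthogonal groups it shows that the Dubrovnik power sum elements are transparent and self-transparent, which addresses a question of Pokorny. We then compute the resulting module. If $M$ is closed and the quantum Frobenius has a simply connected dual group $H$, then the admissible skein module of $M$ is free of rank one over the coordinate ring of the $H$-character scheme of $M$. The ordinary skein module has the same description over the regular characters. It follows that Langlands duality holds at roots of unity for every closed oriented $3$-manifold: an adjoint group and its simply connected dual have isomorphic admissible skein modules, at infinitely many roots of unity on each side. We also record a conditional consequence for the duality conjecture at generic parameters.
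\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{History and Development of the Frobenius Map}

Skein modules are easy to define and hard to compute. One calculation is available for every $3$-manifold: at the classical value of the parameter, the skein module for a group $G$ is the coordinate ring of the $G$-character scheme \cite{Bul97,Sik01}. At a generic value, the skein module of a closed manifold is finite-dimensional \cite{GuJS23}. Ben-Zvi, Gunningham, Jordan and Safronov conjectured that its dimension does not change when $G$ is replaced by the Langlands dual group $G^\vee$. The evidence given in \cite{Jor23} comes from calculations for particular manifolds.

Roots of unity lie between these two cases. Bonahon and Wong \cite{BW16} discovered that, in the Kauffman bracket theory at a root of unity, a knot threaded by a suitable Chebyshev polynomial passes freely through other strands and through itself. L\^e gave a skein theoretic proof \cite{Le15}. As a result the classical skein module acts on the quantum one. The analogue for $SL_n$ was developed in \cite{BH24,Hig24,KLW25}. Transparent elements are known for $G_2$ \cite{BB+23}, and a Frobenius map for the $PGL_2$ skein algebra of the torus was obtained recently \cite{HS+26}. Each of these works treats one group or one family.

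For the Dubrovnik theory, which governs types B, C and D, the role of the Chebyshev polynomials is played by the power sum elements $\widetilde P_k$ of \cite{MPS19,Pok21}. Pokorny asks in \cite[Section 3.1]{Pok21} for a Frobenius map built from them, and identifies two obstacles. The $\widetilde P_k$ are defined over a field which cannot be specialized at roots of unity, and the known commutation relation does not let $\widetilde P_k$ pass through itself.

Once a Frobenius map is available, the skein module becomes a sheaf on a character scheme, and one would like to know which sheaf it is. For surfaces this question led to the unicity and Azumaya theorems \cite{FKL19,GaJS19}. For closed $3$-manifolds, rank one and line bundle statements for the Kauffman bracket appear in \cite{FKL23,Kor25}. Kinnear \cite{Kin24}, building on \cite{BJSS21}, showed by higher categorical methods that the non-semisimple theory defines a line bundle on the character stack. These results are local on the character scheme, so they do not determine the skein module. Our main theorem says that the line bundle is trivial when the dual group is simply connected.

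\section{Outline}

Chapter 2 fixes the definitions and states the facts about quantum groups that we use. There are two skein modules to consider. The ordinary one $\cs(M)$ is built from tilting modules, and generalizes the Kauffman bracket and web skein modules. The admissible one $\cs^\ad(M)$ requires a projective strand to be present. It is the version which belongs to factorization homology \cite{BrH24}.

In Chapter 3 we construct the Frobenius map in all types (Theorem \ref{thm:frobenius}), and apply it to the power sum elements. We also show that $\cs(M)$ and $\cs^\ad(M)$ agree over the regular characters.

Chapter 4 contains the main result, Theorem \ref{thm:main}. For a closed manifold $M$ and a simply connected dual group $H$, it gives an isomorphism
\[
\cs^\ad(M)\cong\C[\Hom(\pi_1M,H)]^H .
\]
No assumption is made on the character scheme, which may be singular, non-reduced or of positive dimension. Depending on the order of the root of unity, $H$ can be $G$ or $G^\vee$, and this gives Langlands duality (Theorem \ref{thm:langlands}). For example, the admissible $SO(2n+1)$ skein module at any root of unity of order divisible by $4$ is isomorphic to the admissible $Sp(2n)$ skein module at any root of unity of odd order.

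Chapter 5 explains what this implies at generic parameters. There our result is conditional, and we do not prove the conjecture of \cite{Jor23} in general.

\chapter{Skein Theory at Roots of Unity}

\section{Foundations and General Notions}

All categories are linear over $\C$. All manifolds are compact and oriented.

\begin{definition}
Let $\mathsf A$ be a ribbon category, $N$ a $3$-manifold, and $\xi$ a finite set of framed, $\mathsf A$-colored points of $\partial N$. The \textbf{skein module} $\Sk_{\mathsf A}(N;\xi)$ is spanned by the isotopy classes of $\mathsf A$-colored ribbon graphs with boundary $\xi$. It is multilinear in the labels of the coupons. The part of a graph inside an embedded cube may be \textbf{collapsed}, that is, replaced by one coupon labelled by its Reshetikhin--Turaev evaluation.

Suppose that $\mathsf A$ has a distinguished tensor ideal, whose objects we call projective. A graph is \textbf{admissible} if it has a projective edge in each component of $N$. The \textbf{admissible skein module} $\Sk^\ad_{\mathsf A}(N;\xi)$ is defined in the same way from admissible graphs, with a collapse allowed only when the part outside the cube is still admissible \cite{CGP23}.
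\end{definition}

For a closed surface $\Sigma$, the \textbf{admissible skein category} has as objects the configurations with a projective point on each component. Its morphisms are skeins in $\Sigma\times I$. We will use three standard facts.

\begin{enumerate}
\item[(S1)] Every admissible graph equals one whose edges are all projective. One pushes a finger of a projective edge along each other edge and fuses the parallel strands.

\item[(S2)] If $N_1$ and $N_2$ are glued along a closed surface $\Sigma$, then the admissible skein module of the union is the tensor product of those of $N_1$ and $N_2$ over the admissible skein category of $\Sigma$ \cite{RST24,BrH24}. The proof makes graphs and isotopies transverse to $\Sigma$, while keeping a projective finger across each component of $\Sigma$.

\item[(S3)] Let $H$ be reductive. Give $\Rep(H)$ its usual symmetry, and let the twist be the action of a central element $z$ with $z^2=1$. Let $N$ be connected, and fix a spin structure on it. Then holonomy identifies the skein module of $N$, with strands colored by $E_1,\dots,E_k$ ending at given framed points, with
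\[
\big(\co(R(N))\otimes E_1\otimes\cdots\otimes E_k\big)^H .
\]
Here $R(N):=\Hom(\pi_1N,H)$ is the representation scheme.
\end{enumerate}

In (S3) the spin structure removes the dependence on framings \cite{Bar99}, after which only the homotopy class of a graph matters. For a wedge of circles the statement is the Peter--Weyl theorem. A $2$-cell imposes the corresponding equation of $R(N)$, and taking invariants is exact; compare \cite{Sik01}. We write $\cx_H(N):=\operatorname{Spec}\co(R(N))^H$ for the \textbf{character scheme}.

\section{Quantum Groups and Their Dual Groups}

Let $G$ be a connected almost simple complex group, with weight lattice $X$, roots $\Phi$ and Weyl group $W$. Normalize the invariant form so that $(\alpha,\alpha)=2$ for short roots. Fix $\kappa\in\Q$ and put
\[
q(\lambda,\mu):=e^{\pi i\kappa(\lambda,\mu)},\qquad
X^*:=\{\lambda\in X\mid \kappa(\lambda,X)\subset\Z\}.
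\]
Let $\ell_\alpha$ be the order of $q(\alpha,\alpha)$. We call $\kappa$ \textbf{Tannakian} if $q(\lambda,\lambda)=1$ for all $\lambda\in X^*$.

Let $\sfc$ be the ribbon category of finite-dimensional $X$-graded modules over Lusztig's divided power quantum group, where the diagonal part of the $R$-matrix is $q$. Let $\sft\subset\sfc$ be the subcategory of tilting modules. An object is \textbf{transparent} if its double braiding with every object is the identity, and $\sfe\subset\sfc$ denotes the subcategory of these. We need the following results.

\begin{enumerate}
\item[(Q1)] $\sft$ is a ribbon subcategory. The characters of its indecomposable objects form a basis of $\Z[X]^W$, and the functor $K^b(\sft)\to D^b(\sfc)$ is an equivalence. These follow from the highest weight structure of $\sfc$ and the tensor product theorem for good filtrations \cite{APW91,Ryo03,Par94}.

\item[(Q2)] $\sfc$ has enough projectives. They are tilting and form a tensor ideal. The Steinberg module $St$ for the simply connected cover is projective and has character
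\[
\prod_{\alpha>0}\frac{e^{\ell_\alpha\alpha/2}-e^{-\ell_\alpha\alpha/2}}{e^{\alpha/2}-e^{-\alpha/2}}
\]
\cite{APW91,Neg23a}. In particular $St\otimes St$ is a projective object of $\sfc$.

\item[(Q3)] $\sfe$ consists of the modules with weights in $X^*$. It is semisimple and its characters span $\Z[X^*]^W$. If $\kappa$ is Tannakian, the quantum Frobenius is a symmetric equivalence $\Rep(H)\simeq\sfe$, where the \textbf{dual group} $H$ is the connected semisimple group with weight lattice $X^*$ and roots $\ell_\alpha\alpha$ \cite{Lus93,Neg23b}. The twist on $\sfe$ is then given by a central element $z\in H$ with $z^2=1$.

\item[(Q4)] If $\kappa$ is Tannakian, the category $\sfb$ of finitely presented $\co(H)$-modules in $\operatorname{Ind}\sfc$ is a finite braided tensor category. The functor $U\mapsto\co(H)\otimes U$ is a braided tensor functor $\sfc\to\sfb$ which preserves projectives, and every object of $\sfb$ is a quotient of an object in its image \cite{Neg23b}.
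\end{enumerate}

The category $\sfb$ is the representation category of a small quantum group. Its only transparent objects are sums of copies of $\mathbf 1$. Indeed, an $\co(H)$-module which is transparent to all free modules lies in $\operatorname{Ind}\sfe$, and equivariant quasi-coherent sheaves on $H$ are free. When $z\ne1$ the ribbon structure of $\sfc$ does not descend to $\sfb$, which is the reason spin structures will appear.

\begin{definition}
The \textbf{ordinary} and \textbf{admissible} skein modules of $G$ at $\kappa$ are
\[
\cs(N;\xi):=\Sk_{\sft}(N;\xi),\qquad \cs^\ad(N;\xi):=\Sk^\ad_{\sfc}(N;\xi).
\]
We omit $\xi$ when it is empty, and add subscripts for the group and parameter when needed.
\end{definition}

By (Q1), any $\chi\in\Z[X]^W$ is a unique integer combination of characters of indecomposable tilting modules. To \textbf{thread} a framed knot by $\chi$ is to color it by this combination.

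\section{Examples of Dual Groups}

\begin{example}[\textit{Divisible order}]\label{ex:divisible}
Let $X^\vee$ be the lattice dual to $X$, and let $\kappa=1/r$ for a positive integer $r$. Call $\kappa$ \textbf{divisible} if $rX^\vee\subset X$, if $r(\mu,\mu)\in2\Z$ for all $\mu\in X^\vee$, and if each $(\alpha,\alpha)/2$ divides $r$. This holds for all multiples $r$ of some integer depending on $G$. Then $X^*=rX^\vee$ and $\ell_\alpha\alpha=r\alpha^\vee$. So $\kappa$ is Tannakian and $H=G^\vee$.
\end{example}

\begin{example}[\textit{Coprime order}]\label{ex:coprime}
Choose a positive integer $d$ such that the form $d(\,,)$ is integral on $X$. Call $\kappa=2d/\ell$ \textbf{coprime} if $\ell$ is prime to $6d$ and to the determinant of this form. Then $X^*=\ell X$ and $\ell_\alpha=\ell$. So $\kappa$ is Tannakian and $H=G$.
\end{example}

\begin{example}[\textit{The Dubrovnik groups}]\label{ex:dubrovnik}
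Let $G$ be $SO(m)$ with $m\geq3$, $m\neq4$, or let $G$ be $Sp(2n)$. Then $X=\Z^n$, where $n$ is the rank, and $q(\epsilon_i,\epsilon_j)=s^{\delta_{ij}}$ for the parameter $s$ of the Dubrovnik skein relation. If $s^2$ has order $\ell$, then $X^*=\ell\Z^n$. The parameter is Tannakian exactly when the order of $s$ is odd or divisible by $4$.

For $G=SO(2n+1)$ and order divisible by $4$, the roots of $H$ are $\ell(\pm\epsilon_i\pm\epsilon_j)$ and $\pm2\ell\epsilon_i$. Hence $H=Sp(2n)$. For $G=Sp(2n)$ and odd order, we again have $H=Sp(2n)$. For $G=Sp(2)=SL_2$, a spin structure identifies $\cs(N)$ with the Kauffman bracket skein module.
\end{example}

\chapter{The Frobenius Homomorphism}

Graphs colored by $\sfe$ are transparent by definition. The difficulty is that the objects of $\sfe$ are usually not tilting, so these graphs do not belong to $\cs(N)$. In this chapter we get around this by resolving them by complexes of tilting modules.

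\section{Threading by Complexes}

Crossing changes are free in $\Sk_\sfe(N)$, so disjoint union makes it a commutative algebra. If $\kappa$ is Tannakian and $N$ is connected, this algebra is $\co(\cx_H(N))$ by (S3).

\begin{theorem}\label{thm:frobenius}
Let $G$, $\kappa$ and $N$ be arbitrary, and let $\xi$ be colored by tilting modules.
\begin{enumerate}
\item The algebra $\Sk_\sfe(N)$ acts on $\cs(N;\xi)$ and on $\cs^\ad(N;\xi)$. A framed link colored by $E_1,\dots,E_k$ acts by adjoining the same link, threaded by the characters of $E_1,\dots,E_k$.
\item A component threaded by any $\chi\in\Z[X^*]^W$ may be passed through any other strand, and through itself, without changing the class in $\cs(N;\xi)$.
\end{enumerate}
\end{theorem}

The work is contained in the following lemma.

\begin{lemma}\label{lem:retraction}
There are linear maps $\tau:\Sk_\sfc(N;\xi)\to\Sk_\sft(N;\xi)$ which are natural for embeddings, compatible with disjoint unions of manifolds, and fix every graph colored by $\sft$. A knot colored by $U$ is sent to the same knot threaded by the character of $U$. The same holds for admissible skein modules, and in that case $\tau$ is an isomorphism.
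\end{lemma}

\begin{proof}
Bounded complexes in $\sft$ form a ribbon category under the Koszul sign rule. Forgetting the differential is a ribbon functor to $\sft\boxtimes\mathsf{sVec}$, where super vector spaces have trivial twist. A closed graph colored by super vector spaces has a numerical value independent of its embedding. Expanding into homogeneous pieces therefore sends a graph colored by complexes and chain maps to a signed sum of $\sft$-colored graphs of the same shape. This is compatible with collapsing.

We claim that the sum vanishes when one coupon is null-homotopic. Fix the graph and its edge colors, and order the coupons. Let $U_c$ and $V_c$ be the source and target of the coupon $c$. The expansion makes sense for labels of any degree, so it is a linear map on the degree zero part of the complex
\[
\bigotimes_c\Hom^\bullet(U_c,V_c).
\]
The differential of this complex is a sum over the ends of edges. Each term composes the differential of an edge color with the label at that end. Sliding the differential along the edge shows that the two ends cancel, the signs being those which make the evaluation $U^*\otimes U\to\mathbf 1$ a chain map. Edges meeting $\partial N$ have zero differential. So the map kills boundaries. A tensor product of cycles, one of which is a boundary, is a boundary, and the claim follows.

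We obtain a map $\Sk_{K^b(\sft)}\to\Sk_\sft$. Define $\tau$ by composing it with the map induced by the ribbon functors $\sfc\to D^b(\sfc)\simeq K^b(\sft)$. On a knot it takes the Euler characteristic of a tilting resolution, which is determined by the character. The other properties are clear from the construction.

Projective colors are tilting and are left unchanged, so the construction also applies to admissible skeins. There the map $\Sk^\ad_\sft\to\Sk^\ad_\sfc$ is onto by (S1), and $\tau$ is a left inverse to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frobenius}]
Disjoint union makes $\Sk_\sfc(N;\xi)$ a module over $\Sk_\sfe(N)$, since the relative position of a transparent graph is immaterial. For $x\in\cs(N;\xi)$ and $f\in\Sk_\sfe(N)$, put $f\cdot x:=\tau(f\sqcup x)$. By Lemma \ref{lem:retraction}, $\tau$ may be computed separately in disjoint neighborhoods of disjoint graphs. Hence
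\[
\tau\big(f\sqcup\tau(f'\sqcup x)\big)=\tau(f\sqcup f'\sqcup x).
\]
So we have an action, and it is given on links by threading. The admissible case is the same. For the second statement, use (Q3) to write $\chi$ as a combination of characters of objects of $\sfe$. The crossing changes hold for each term in $\Sk_\sfc(N;\xi)$, and we apply $\tau$.
\end{proof}

For $N=\Sigma\times I$, the map $f\mapsto f\cdot\varnothing$ is an algebra homomorphism into the center of the skein algebra. For $G=SL_2$ it is the map of \cite{BW16}.

\section{Power Sum Elements}

The power sum elements of \cite{MPS19,Pok21} are defined over $\Q(s,v)$ by
\[
\sum_{k\geq1}\frac{\widetilde P_k}{k}t^k=\ln\sum_{j\geq0}\tilde h_jt^j,
\]
where $\tilde h_j$ is the annular closure of the BMW symmetrizer. Put $v=s^{1-m}$, so that the Dubrovnik theory maps to the $SO(m)$ theory. For generic $s$, the element $\tilde h_j$ becomes the character of the traceless part of the $j$th symmetric power. These characters have generating function $(1-t^2)/\det(1-tg)$. Hence $\widetilde P_k$ becomes
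\begin{equation}\label{eq:powersum}
\operatorname{tr}(g^k)-1-(-1)^k\in\Z[X]^W.
\end{equation}
This has integer coefficients, so it can be threaded at every value of $s$. It lies in $\Z[k\Z^n]^W$. Theorem \ref{thm:frobenius} now removes both of the obstacles raised in \cite{Pok21}.

\begin{corollary}
Suppose that $s^{2k}=1$. In the $SO(m)$ skein module of any $3$-manifold, a knot threaded by $\widetilde P_k$ passes through every strand and through itself.
\end{corollary}

\begin{remark}
Some specialization of $v$ is unavoidable. Evaluating \eqref{eq:powersum} on the unknot for all $m$ gives
\[
\langle\widetilde P_k\rangle=\frac{v^{-k}-v^k}{s^k-s^{-k}}-(-1)^k,
\]
which has a pole at $s^{2k}=1$ unless $v^{2k}=1$. The corollary concerns $\cs_{SO(m)}(N)$, and we make no claim about the two-variable Dubrovnik module itself.
\end{remark}

\section{Relationship With the Admissible Skein Module}

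From now on $\kappa$ is Tannakian. Let $N$ be connected. The Weyl discriminant of $H$ is
\[
\Delta:=\prod_{\alpha\in\Phi}(1-e^{\ell_\alpha\alpha}).
\]
For $\gamma\in\pi_1N$, let $\Delta_\gamma$ be the function $\rho\mapsto\Delta(\rho(\gamma))$ on $\cx_H(N)$. Call a character \textbf{regular} if some $\Delta_\gamma$ is nonzero there, which means that its image contains a regular semisimple element. Every Zariski dense representation is regular. For $H=SL_2$, only the finitely many central characters fail to be regular.

\begin{proposition}\label{prop:comparison}
The natural map $j:\cs^\ad(N)\to\cs(N)$ is $\co(\cx_H(N))$-linear. Its kernel and cokernel are killed by $\Delta_\gamma^2$ for every $\gamma$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:retraction} we may use tilting colors on both sides, and then $j$ just forgets admissibility. It is linear by the construction of the actions. By (Q2),
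\[
\Delta=\operatorname{ch}(St\otimes St)\prod_{\alpha\in\Phi}(1-e^\alpha),
\]
so threading by $\Delta$ gives a combination of projective colors.

Given a graph $x$, let $j'(x)\in\cs^\ad(N)$ be obtained by adjoining two knots in the class $\gamma$, each threaded by $\Delta$. Together with either knot, $x$ is already admissible, and the other knot acts as $\Delta_\gamma$. So $j'(x)$ is independent of the position of each knot. We may thus keep both knots away from any given isotopy or collapse of $x$, and $j'$ is well defined on $\cs(N)$. Both $jj'$ and $j'j$ are multiplication by $\Delta_\gamma^2$.
\end{proof}

\chapter{The Skein Module of a Closed 3-Manifold}

In this chapter we compute $\cs^\ad(M)$ for closed $M$. First we write it as the invariant part of a module $\cl$ over the representation scheme. Next we use surgery to show that $\cl$ is a line bundle, which compares two splittings of an Azumaya algebra attached to a Heegaard surface. Finally, a topological argument shows that the two splittings agree.

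\section{The Main Theorem and Langlands Duality}

Let $M$ be a closed connected $3$-manifold, and fix a spin structure on it.

\begin{theorem}\label{thm:main}
Suppose that $\kappa$ is Tannakian and that the dual group $H$ is simply connected. Then $\cs^\ad(M)$ is a free module of rank one over $\co(\cx_H(M))$.
\end{theorem}

Before turning to the proof, let's draw the consequences. The first follows from Proposition \ref{prop:comparison}.

\begin{corollary}
Under the same hypotheses, there is an element of the ordinary skein module $\cs(M)$ which freely generates it over the open subscheme of regular characters. In particular, the Kauffman bracket skein module at a root of unity of odd order is a trivial line bundle over the non-central characters.
\end{corollary}

\begin{theorem}\label{thm:langlands}
Let $G$ be an adjoint group. Let $\kappa$ be any divisible parameter for $G$, and let $\kappa'$ be any coprime parameter for $G^\vee$. Then there are isomorphisms of $\co(\cx_{G^\vee}(M))$-modules
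\[
\cs^\ad_{G,\kappa}(M)\;\cong\;\co(\cx_{G^\vee}(M))\;\cong\;\cs^\ad_{G^\vee,\kappa'}(M).
\]
Likewise, if the order of $s$ is divisible by $4$ and the order of $s'$ is odd, then
\[
\cs^\ad_{SO(2n+1),s}(M)\;\cong\;\co(\cx_{Sp(2n)}(M))\;\cong\;\cs^\ad_{Sp(2n),s'}(M).
\]
In both cases the ordinary skein modules are isomorphic over the regular characters.
\end{theorem}

\begin{proof}
The groups $G^\vee$ and $Sp(2n)$ are simply connected. Apply Theorem \ref{thm:main} and Proposition \ref{prop:comparison} to Examples \ref{ex:divisible}, \ref{ex:coprime} and \ref{ex:dubrovnik}.
\end{proof}

The rest of the chapter proves Theorem \ref{thm:main}. Simple connectivity is not used until Section \ref{sec:trivial}.

\section{Skeins With Local Coefficients}

For $U,V\in\sfc$, let $\uHom(U,V)$ be the largest transparent subobject of $V\otimes U^*$, regarded as a representation of $H$. Its underlying vector space is the space of morphisms between the images of $U$ and $V$ in $\sfb$. Its invariant part is $\Hom_\sfc(U,V)$. It comes with an evaluation morphism $\uHom(U,V)\otimes U\to V$ in $\sfc$.

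Consider a graph in a cube, running from $U$ to $V$, with edges colored by $\sfc$ and unlabelled coupons $c$. Put $E_c:=\uHom(U_c,V_c)$. Run a strand colored by $E_c$ from the bottom of the cube to $c$, and label $c$ by the evaluation. The result is a morphism $\bigotimes_cE_c\otimes U\to V$, or equivalently an equivariant map
\begin{equation}\label{eq:evaluation}
\bigotimes_cE_c\longrightarrow\uHom(U,V).
\end{equation}
The new strands are transparent, so only their framings modulo $2$ matter. These are fixed by lifting the frame of each coupon to the spin structure of the cube. For upright coupons with their standard lifts, \eqref{eq:evaluation} is the usual evaluation of a diagram in $\sfb$.

\begin{definition}
Let $K$ be a commutative $\C$-algebra, $N$ a spin $3$-manifold, and $\rho$ a principal bundle on $N$ for the discrete group $H(K)$. A \textbf{twisted graph} has edges colored by $\sfc$. Each coupon $c$ carries a spin lift of its frame, a point in the fiber of $\rho$, and a label in $K\otimes E_c$. Changing the lift multiplies the label by $z$, and changing the point by $h\in H(K)$ multiplies it by $h^{-1}$. Let $\cs(N,\rho;\xi)$ be the admissible skein module of twisted graphs over $K$, with collapsing defined by \eqref{eq:evaluation}.
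\end{definition}

This construction commutes with extension of scalars in $K$. A trivialization of $\rho$ identifies it with $K$ tensored with the module for the trivial bundle over $\C$. The gluing property (S2) holds with the same proof, because that proof only moves graphs by isotopy and collapses them in small cubes, where $\rho$ is trivial.

Taking $K=\co(R(M))$ and the tautological bundle gives a $K$-module
\[
\cl:=\cs(M,\rho_{\mathrm{univ}}).
\]
It is $H$-equivariant, where $H$ acts on $R(M)$ by conjugation and on all the labels.

\begin{lemma}\label{lem:invariants}
There is an $\co(\cx_H(M))$-linear isomorphism $\cs^\ad(M)\cong\cl^H$.
\end{lemma}

\begin{proof}
Morphisms of $\sfc$ are invariant labels, so there is a map $\varphi:\cs^\ad(M)\to\cl^H$. In $\sfb$ an object $E$ of $\sfe$ is a sum of copies of $\mathbf 1$. So in $\cl$ we may cut an $E$-colored strand by inserting a basis and its dual basis, and then retract the two halves. This shows that an $\sfe$-colored graph evaluates to its holonomy. In particular $\varphi$ is linear over $\co(\cx_H(M))$.

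To construct the inverse, fix an admissible graph with unlabelled coupons, and join each coupon to the base point by a framed path. Its twisted labellings form the module $K\otimes\bigotimes_cE_c$. The module $\cl$ is the quotient of the sum of these modules by isotopies and collapses, which are equivariant maps. Since $H$ is reductive, $\cl^H$ has the same presentation with every term replaced by its invariants.

By (S3), an invariant labelling is a skein colored by $\sfe$, with an $E_c$-colored strand ending at each coupon $c$. Attaching these strands by the evaluation morphisms gives an element of $\cs^\ad(M)$, which is well defined by transparency. This respects isotopies, and it respects collapses by the definition of \eqref{eq:evaluation}. So it defines a map $\psi:\cl^H\to\cs^\ad(M)$. Clearly $\psi\varphi=\id$, and $\varphi\psi=\id$ by the first paragraph.
\end{proof}

Fix a projective $P\in\sfc$ whose image is a projective generator of $\sfb$. For a closed spin surface $\Sigma$ with a bundle $\rho$, let $\ca(\Sigma,\rho)$ be the endomorphism algebra of the object with one $P$-colored point on each component. Any admissible configuration can be fused to one projective point on each component. So it is a retract of a sum of copies of this object. Modules over the skein category are therefore the same as $\ca(\Sigma,\rho)$-modules, and the gluing in (S2) is the tensor product over this algebra. We write $V(N,\rho)$ for the $\ca(\partial N,\rho)$-module defined by $N$. Reversing the orientation of $\Sigma$ exchanges left and right modules.

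\section{The Sphere and the Solid Torus}

In this section $K=\C$ and $\rho$ is trivial, so we drop it from the notation. When $z=1$, the two lemmas below are forms of the known invertibility of the skein theory of a modular category \cite{BJSS21,CGHP23}. We give direct proofs which allow $z\neq1$.

A finite-dimensional module over the skein category of a connected surface can be restricted to a small disc. There it has the form $Q\mapsto\Hom_\sfb(Q,Z)$, for $Q$ projective. We call $Z\in\sfb$ its \textbf{underlying object}.

\begin{lemma}\label{lem:sphere}
The algebra $\ca(S^2)$ is a matrix algebra, and $V(D^3)$ is its simple module.
\end{lemma}

\begin{proof}
Every graph in $S^2\times I$ can be pushed off an axis $\{\infty\}\times I$. So $\ca(S^2)$ is a quotient of $\End_\sfb(P)$, and its finite-dimensional modules form a full subcategory of $\sfb$.

Let $Z$ be an object of this subcategory, let $Q\to Z$ be a surjection from a projective color, and let $U\in\sfc$. Consider two tangles $Q\otimes U\otimes U^*\to Q$. In the first, $U$ is joined to $U^*$ by a cap. In the second, $U$ winds once around $Q$ before being capped. They are isotopic in $S^2\times I$, because a meridian of the $Q$-strand bounds a disc on the other side of the sphere. Composing with $Q\to Z$ shows that the double braiding of $Z$ and $U$ is trivial. By (Q4), $Z$ is transparent, and hence a sum of copies of $\mathbf 1$.

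The underlying object of $V(D^3)$ is $\mathbf 1$. So this module is simple and every finite-dimensional module is a sum of copies of it.
\end{proof}

\begin{lemma}\label{lem:torus}
Let $N\subset S^3$ be an unknotted solid torus with the induced spin structure. Then $V(N)$ is a finite-dimensional simple $\ca(\partial N)$-module.
\end{lemma}

\begin{proof}
Draw $N$ as a cube with an arch attached to its top, and cut along a meridian disc of the arch. Since $\Hom_\sfb(Q,-)$ is exact for projective $Q$, the underlying object of $V(N)$ is the coend
\[
L=\int^UU^*\otimes U.
\]
Here $U$ runs over our colors. They include a projective generator, so this is the coend of $\sfb$ \cite[Chapter 5]{KL01}.

The object $L$ is a Hopf algebra in $\sfb$, with product $m$, unit $\eta$, coproduct $\delta$, counit $\varepsilon$ and antipode $S$. It has a Hopf pairing $\omega$, given by the double braiding \cite{KL01}. Shimizu proved that $\omega$ is non-degenerate for every finite braided tensor category whose transparent objects are trivial \cite{Shi19}.

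Let $Z\subset L$ underlie a nonzero submodule. Two operations take place in a collar of $\partial N$. Adding a loop parallel to the core, with a leg running to the boundary, realizes $m$. Adding such a loop along a meridian realizes $(\omega\otimes\id)(\id\otimes\delta)$. So both maps send $L\otimes Z$ into $Z$. By non-degeneracy of $\omega$ we get
\[
m(L\otimes Z)\subset Z,\qquad\delta(Z)\subset L\otimes Z.
\]
Since $(\id\otimes\varepsilon)\delta=\id$, the restriction of $\varepsilon$ to $Z$ is nonzero, and hence onto. Since $\eta\varepsilon=m(S\otimes\id)\delta$ preserves $Z$, the object $Z$ contains the unit. It is a left ideal, so $Z=L$.
\end{proof}

\section{Invariance Under Surgery}

\begin{lemma}\label{lem:surgery}
Suppose that $N$ and $N'$ are spin cobordant relative to their common boundary, and that $\rho$ is defined on the whole cobordism. Then $V(N,\rho)\cong V(N',\rho)$ as $\ca(\partial N,\rho)$-modules.
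\end{lemma}

\begin{proof}
It is enough to treat one handle, of index $k$. It replaces $N_1=S^{k-1}\times D^{4-k}$ by $N_2=D^k\times S^{3-k}$. Both lie in the boundary of the handle $D^4$, where $\rho$ is trivial and the spin structure is standard. By gluing and extension of scalars, it suffices to prove that $V(N_1)\cong V(N_2)$ as modules over their common boundary, with $K=\C$.

Let $V=V(D^3)$. By Lemma \ref{lem:sphere}, $\ca(S^2)=\End(V)$, and the oppositely oriented ball has module $V^*$. Hence $V(S^3)=V^*\otimes_{\ca(S^2)}V=\C$, which settles $k=0,4$. The bimodule isomorphism $V\otimes V^*\cong\ca(S^2)$ settles $k=1,3$.

Let $k=2$, and write $\ca$ for the algebra of the boundary torus. For $i=1,2$ we have
\[
\Hom_\ca\big(V(N_i),V(\overline N_2)^*\big)\cong\big(V(\overline N_2)\otimes_\ca V(N_i)\big)^*=V(\overline N_2\cup N_i)^*.
\]
The closed manifold on the right is $S^3$ or $S^2\times S^1$. Its skein module is $\C$ by the cases already treated. So there is a nonzero map $V(N_i)\to V(\overline N_2)^*$. All these modules are simple by Lemma \ref{lem:torus}, and therefore $V(N_1)\cong V(\overline N_2)^*\cong V(N_2)$.
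\end{proof}

The next proposition is a skein theoretic form of Kinnear's relative invertibility theorem \cite{Kin24}.

\begin{proposition}\label{prop:invertible}
For any spin $3$-manifold $N$ and any $\rho$, the $K$-module $V(N,\rho)$ is finitely generated, projective and faithful, and
\[
\ca(\partial N,\rho)\cong\End_K\big(V(N,\rho)\big).
\]
In particular, $\cl$ is a line bundle on $R(M)$, and $\ca(\Sigma,\rho)$ is an Azumaya algebra for every closed $\Sigma$.
\end{proposition}

\begin{proof}
Write $\ca=\ca(\partial N,\rho)$, $V=V(N,\rho)$ and $V'=V(\overline N,\rho)$. The manifold $N\times I$ is a null-cobordism of the double of $N$. It is also a cobordism, relative to the boundary, from $N\sqcup\overline N$ to $\partial N\times I$. The spin structure and $\rho$ extend over it. Lemma \ref{lem:surgery} gives bimodule isomorphisms
\[
V'\otimes_\ca V\cong K,\qquad V\otimes_KV'\cong\ca.
\]
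So $V$ is a Morita equivalence between $\ca$ and $K$, which is the first assertion.

For closed $N$ we have $\ca=K$, so $V$ is invertible. For $N=\Sigma\times I$, the argument shows that $\ca(\Sigma,\rho)$ is a Morita equivalence between $\ca(\Sigma,\rho)\otimes_K\ca(\Sigma,\rho)^{\mathrm{op}}$ and $K$. This is the Azumaya property.
\end{proof}

\section{Triviality of the Line Bundle}\label{sec:trivial}

Now assume that $H$ is simply connected. Then $\pi_2(H)=0$, and $H_4(BH;\Z)\cong\pi_3(H)$ is torsion-free. The variety $H^g$ has trivial Picard group, and its only units are constants. In topological statements, schemes stand for their complex points.

Choose a Heegaard splitting $M=N_1\cup_\Sigma N_2$ of genus $g$, with the base point on $\Sigma$. Put
\[
R=R(M),\qquad Y_i=R(N_i)\cong H^g,\qquad Y=R(\Sigma)=\mu_g^{-1}(1),
\]
where $\mu_g:H^{2g}\to H$ is the product of commutators. Then $R\subset Y_i\subset Y$.

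Any loop $\gamma$ in $R$ bounds a disc $D_i\to Y_i$ for each $i$. The two discs form a sphere
\[
f:S^2=D_1\cup D_2\longrightarrow Y.
\]
Stabilizing the splitting leaves $R$ unchanged, and embeds $Y$ and $Y_i$ in their new versions by setting the new generators equal to $1$. So the same discs can be used after stabilization. We split the analysis of $f$ into two lemmas.

Since $\pi_2(H)=0$, the map $f$ extends to $F:D^3\to H^{2g}$. The map $u:=\mu_gF$ equals $1$ on $S^2$, so it defines an element of $\pi_3(H)$.

\begin{lemma}\label{lem:chernweil}
The class of $u$ in $\pi_3(H)$ is zero.
\end{lemma}

\begin{proof}
A family of representations of $\pi_1N$, parametrized by a space $B$, defines a principal $H$-bundle on $N\times B$. We compare the classes of three such bundles in $H_4(BH;\Z)$.

Write $\Sigma=\Sigma^\circ\cup D^2$, with the base point on $\partial\Sigma^\circ$. The bundle on $\Sigma\times S^2$ defined by $f$ extends over $\Sigma^\circ\times D^3$ by means of $F$. So $\Sigma\times S^2$ has the same class as the sphere
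\[
S^4=(D^2\times S^2)\cup(\partial\Sigma^\circ\times D^3).
\]
On this sphere the bundle is trivialized on the first piece, and has holonomy $u$ around the circle factor of the second. Its class is therefore $\pm[u]$.

Next, the discs $D_i$ give bundles on $N_i\times D_i$, which agree on the overlap $\Sigma\times S^1$. Orient the $N_i$ from $M$ and the $D_i$ from $S^2$. Then
\[
\partial\big([N_1\times D_1]-[N_2\times D_2]\big)=[\Sigma\times S^2]-[M\times S^1].
\]
So $\pm[u]$ is also the class of the bundle on $M\times S^1$ defined by $\gamma$.

The space $R$ is semialgebraic, so after a homotopy and a reparametrization $\gamma$ is smooth as a map into a power of $H$. The bundle on $M\times S^1$ then has a connection which is flat on every slice $M\times\{t\}$. Its curvature has the form $dt\wedge\beta$, so every invariant quadratic form vanishes on it. By Chern--Weil theory, all classes in $H^4(BH;\C)$ vanish on $[M\times S^1]$. Since $H_4(BH;\Z)$ is torsion-free, $[u]=0$.
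\end{proof}

\begin{lemma}\label{lem:stabilize}
After finitely many stabilizations, $f$ is null-homotopic in $Y$.
\end{lemma}

\begin{proof}
Choose $a_1,a_2\in H$ generating a Zariski dense subgroup, and put $y=(a_1,1,a_2,1)\in H^4$. Then $\mu_2(y)=1$. The image of the derivative of $\mu_2$ at $y$ contains
\[
(\operatorname{Ad}a_1-1)\mathfrak h+(\operatorname{Ad}a_2-1)\mathfrak h,
\]
where $\mathfrak h$ is the Lie algebra of $H$. The orthogonal complement of this space under the Killing form is the common fixed space of $a_1$ and $a_2$, which is zero. So $\mu_2$ has a continuous section $\sigma$ on a neighborhood $\Omega$ of $1$, with $\sigma(1)=y$.

By Lemma \ref{lem:chernweil}, $u$ lies in the identity component of the topological group of maps $(D^3,S^2)\to(H,1)$. Hence $u^{-1}=u_1\cdots u_k$, where each $u_j$ takes values in $\Omega$ and equals $1$ on $S^2$. The map
\[
(F,\sigma u_1,\dots,\sigma u_k):D^3\longrightarrow H^{2(g+2k)}
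\]
takes values in $\mu_{g+2k}^{-1}(1)$. Its restriction to $S^2$ is $(f,y,\dots,y)$. Moving $a_1$ and $a_2$ to $1$ along paths deforms this restriction to $(f,1,\dots,1)$, without leaving $\mu_{g+2k}^{-1}(1)$. The last map is $f$ after $2k$ stabilizations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $R$ has finitely many components, each with finitely generated fundamental group. Choose generating loops for all of them. By Lemma \ref{lem:stabilize}, we may choose the Heegaard splitting so that the sphere attached to each of these loops is null-homotopic in $Y$.

Apply Proposition \ref{prop:invertible} to the tautological bundles. We get an Azumaya algebra $\ca$ on $Y$. We also get a vector bundle $V_1=V(N_1,\rho_{\mathrm{univ}})$ on $Y_1$, and a vector bundle $V_2$ on $Y_2$, defined as the dual of $V(N_2,\rho_{\mathrm{univ}})$. All of these are $H$-equivariant, and $\ca|_{Y_i}=\End(V_i)$. The $Y_i$ are connected and contain the trivial representation, so $V_1$ and $V_2$ have the same rank $p$. By gluing,
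\[
\cl\cong V_2^*|_R\otimes_\ca V_1|_R\cong\Hom_\ca(V_2|_R,V_1|_R)
\]
as equivariant line bundles.

Since $Y_i\cong H^g$, each $V_i$ has an algebraic volume form, unique up to a constant. The group $H$ scales it by a character, so it is invariant. Let $T\to R$ be the scheme of $\ca$-linear isomorphisms $V_2\to V_1$ of determinant $1$. This is a torsor under the group of $p$th roots of unity. In particular it is a finite \'etale cover, and $H$ acts on it.

We claim that $T$ has trivial monodromy along each chosen loop $\gamma$. Since $f$ is null-homotopic, $f^*\ca$ is isomorphic to the constant bundle of algebras $\End(\C^p)$ on $S^2$. Over the disc $D_i$, the module isomorphisms $\C^p\to V_i$ of determinant $1$ form a covering space. So there is a continuous family $\phi_i$ of them. On the equator, $\phi_1\phi_2^{-1}$ is a section of $\gamma^*T$, which proves the claim.

Thus $T\to R$ is a trivial covering on complex points. A scheme of finite type over $\C$ has the same connected components as its space of complex points. So each component of $T$ is \'etale of degree one over a component of $R$, and $T$ has an algebraic section $e$. The connected group $H$ preserves each component of $T$, so $e$ is invariant.

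We have found an invariant generator $e$ of the line bundle $\cl$. By Lemma \ref{lem:invariants},
\[
\cs^\ad(M)\cong\cl^H=\co(R)^H\,e.\qedhere
\]
\end{proof}

\begin{remark}
If $H$ is not simply connected, Lemma \ref{lem:invariants} and Proposition \ref{prop:invertible} still identify $\cs^\ad(M)$ with the invariant sections of an equivariant line bundle on $R(M)$. We have not determined this line bundle.
\end{remark}

\chapter{Partial Results at Generic Parameters}

\section{A Bound From the Dual Group}

Let $d_G(M)$ be the dimension of the $G$-skein module of $M$ at a generic parameter. The conjecture of \cite{Jor23} is that $d_G(M)=d_{G^\vee}(M)$. Our results imply this under additional hypotheses.

Replace $\pi i\kappa$ by $\pi i\kappa+h$. Tilting modules deform over $\C[[h]]$, and their morphism spaces are free and commute with base change. Let $\cs_h(M)$ be the resulting skein module, which we do not complete. Its reduction modulo $h$ is $\cs(M)$, and inverting $h$ gives a vector space of dimension $d_G(M)$.

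\begin{proposition}
Let $G$ be an adjoint group and let $M$ be closed and connected.
\begin{enumerate}
\item If $\cs_h(M)$ is finitely generated for $G$ at some divisible parameter, then
\[
d_G(M)\leq\dim\co(\cx_{G^\vee}(M)).
\]
\item Suppose that, for both $G$ and $G^\vee$, the module $\cs_h(M)$ is finitely generated at some divisible parameter and is free of finite rank at $\kappa=0$. Suppose also that $H^1(\pi_1M;\operatorname{Ad}\rho)=0$ for every $\rho:\pi_1M\to G$. Then $d_G(M)=d_{G^\vee}(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\cs^\ad_h(M)$ using the deformations of the projective modules. Its reduction modulo $h$ is $\cs^\ad(M)$. Adjoining a small unknot colored by $P$ makes any graph admissible, and multiplies it by the quantum dimension of $P$. This is a nonzero power series in $h$. So if $\cs_h(M)$ is finitely generated, the image of $\cs_h^\ad(M)$ in it is finitely generated of the same rank. Reducing the surjection onto this image modulo $h$ gives
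\begin{equation}\label{eq:bound}
d_G(M)\leq\dim\cs^\ad_{G,\kappa}(M).
\end{equation}
This argument applies to any group. The first statement now follows from Theorem \ref{thm:langlands}.

In the second statement, freeness at $\kappa=0$ gives
\[
d_G(M)=\dim\co(\cx_G(M)),\qquad d_{G^\vee}(M)=\dim\co(\cx_{G^\vee}(M)).
\]
So $d_G(M)\leq d_{G^\vee}(M)$ by the first statement. For the reverse inequality, take the group $G^\vee$ at a divisible parameter, where the dual group is $G$. The vanishing of $H^1$ means that $\Hom(\pi_1M,G)$ is a finite disjoint union of reduced orbits, and their number is $\dim\co(\cx_G(M))$. On each orbit, the invariant sections of an equivariant line bundle form a space of dimension at most one. Hence \eqref{eq:bound}, Lemma \ref{lem:invariants} and Proposition \ref{prop:invertible} give $d_{G^\vee}(M)\leq d_G(M)$.
\end{proof}

\renewcommand{\bibname}{References}
\end{document}
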